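\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Relay}{\textsc{Relay}}
\newcommand{\List}{\textsc{List}}
\newcommand{\Contract}{\textsc{Contract}}

\title{Compressed Sensing from Any Denoiser via Gaussian Samplers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms for structured sparse recovery usually project onto a non-convex set, and every new structure calls for a new projection routine. We show that it is enough to be able to remove Gaussian noise. Suppose some procedure estimates $\theta\in\R^d$ from $\theta+N(0,\sigma^2I)$ with squared error $W\sigma^2$. Then $(1+\eps)W+\mathrm{polylog}\,d$ Gaussian measurements and polylogarithmically many calls to the procedure recover $\theta$ to inverse-polynomial accuracy, and recovery is stable under noise. The procedure is a black box: it may be discontinuous, randomized, and wrong most of the time. The leading constant is optimal. Hence the measurement threshold predicted by Donoho, Johnstone and Montanari is achievable for every denoiser, whereas earlier proofs needed Lipschitz continuity or convexity. We also show that, for any sparsity model, either a Lagrangian relaxation or a constant-factor approximation of the heaviest support can replace the projection.
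\end{abstract}

\section{Introduction}

A signal with known structure can be recovered from few linear measurements. Model-based compressive sensing \cite{BCDH10} makes this precise for sparsity: if the support belongs to a family $\M$ of $k$-sets, then $O(k+\log|\M|)$ measurements suffice. The recovery algorithm has to project onto the model in every iteration, and this step is often slow or NP-hard.

M\k{a}dry, Mitrovi\'c and Schmidt \cite{MMS17} asked whether structure can be exploited at the computational price of ordinary sparsity. They gave a positive answer for separated sparsity, where a perturbed Lagrangian relaxation yields an exact projection, and they left other constraint sets open. Their argument rests on total unimodularity, which most models lack. So what must one be able to compute about a class of signals in order to recover its members efficiently?

In this paper we show that, for Gaussian measurements, it suffices to solve the simplest estimation problem for the class: every coordinate is observed once, with independent Gaussian noise. Donoho, Johnstone and Montanari \cite{DJM13} predicted that the normalized risk of a denoiser equals the number of measurements at which recovery with that denoiser succeeds. Metzler, Maleki and Baraniuk \cite{MMB16} observed this behavior for image denoisers. The proofs known to us require a denoiser that is Lipschitz or comes from a convex penalty. This excludes the combinatorial algorithms of structured sparsity, whose output jumps when the optimal support changes.

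We give a reduction that attains the predicted threshold with no regularity assumption. It also covers signals whose complexity $W$ is much smaller than $d$, and its overhead is polylogarithmic. A simple reduction in the other direction shows that denoising is necessary for regression at the same error rate.

The difficulty is that an iterative algorithm reuses its measurements. Its iterates become correlated with the matrix, and an arbitrary denoiser promises nothing on the resulting inputs. We turn a batch of measurements into a \emph{sampler}, which converts a fixed sequence of rough estimates of $\theta$ into nearly independent Gaussian observations of $\theta$. We then let two samplers supply each other's estimates. A short likelihood argument shows that this feedback does no harm.

\section{Denoising and sparse recovery}

We write $\norm{\cdot}$ for the Euclidean and operator norms and $\norm{\cdot}_F$ for the Frobenius norm. The vector $x_S$ agrees with $x$ on $S$ and is zero elsewhere, and $c(S)=\sum_{i\in S}c_i$. The letter $g$ denotes a standard Gaussian vector. Constants $C$ are absolute, and constants $C_\eps$ depend only on $\eps$. We count operations on real numbers, including drawing a Gaussian. For probability densities $p,q$ and $\lambda>0$, let
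\[
\Ex_\lambda(p\|q)=\int(p-\lambda q)_+ .
\]
This is convex in $p$, and $\Ex_1$ is the total variation distance.

\paragraph{Denoisers.} A denoiser is any measurable, possibly randomized, map $D:\R^d\times(0,\infty)\to\R^d$. We call it \emph{$(W,b,p)$-good at $\theta$} if for every $\sigma>0$,
\[
\Pr\big[\norm{D(\theta+\sigma g,\sigma)-\theta}^2\le W\sigma^2+b^2\big]\ge p .
\]
Here $W$ acts as a number of degrees of freedom, and $b$ allows for signals that only approximately have the structure. By Markov's inequality, a denoiser with mean squared error at most $W\sigma^2$ is $((1+\eps)W,0,\eps/2)$-good for every $\eps\in(0,1)$.

\begin{problem}\label{prob}
Fix $\theta\in\R^d$ and $e\in\R^n$ with $\norm\theta\le R$ and $\norm e\le\tau\sqrt n$, where $R>0$. Let $X\in\R^{n\times d}$ have independent $N(0,1)$ entries, and let $y=X\theta+e$. Estimate $\theta$, given $X$, $y$, the bounds $R,\tau,b$, and black-box access to a denoiser that is good at $\theta$.
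\end{problem}

\section{The algorithm and our results}

\subsection{Algorithm}

A \emph{sampler} owns some rows of $(X,y)$ and has radii $R_1>\dots>R_L$. In its $t$-th call it receives a finite list of vectors, called a \emph{hint}. The hint is \emph{valid} if one of its vectors lies within $R_t$ of $\theta$. The sampler answers with a vector that imitates $N(\theta,\sigma_t^2I)$, where $\sigma_t$ is fixed in advance. Section~\ref{sec:sampler} builds two kinds. A \emph{twisted} sampler is accurate in total variation. A \emph{plain} sampler is less accurate, but needs about half as many rows for the same $\sigma_t$.

There are two subroutines, both specified in Section~\ref{sec:loop}. $\List(z)$ runs the denoiser on several random perturbations of $z$. $\Contract(\cL,r)$ uses plain samplers to turn a list with a vector within $r$ of $\theta$ into a list with a vector within $r/(2K^2)$, where $K$ is a constant. It owns almost all rows and uses the same rows in every call.

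\begin{center}
\fbox{\parbox{0.93\textwidth}{
\textbf{Algorithm \Relay}, with at most $T$ rounds.
\begin{enumerate}\itemsep0pt
\item Set $r_0=C_\eps(b+\tau)$ and $R_t=2^{1-t}\max\{R,r_0\}$. Let $L$ be the largest $t\le T$ with $R_t\ge r_0$.
\item Create twisted samplers $\mathsf A$ with radii $R_t$ and $\mathsf A'$ with radii $KR_t$. Set $\cL=\{0\}$.
\item For $t=1,\dots,L$: set $\cL'=\List(\mathsf A(\cL))$, and then $\cL=\Contract(\List(\mathsf A'(\cL')),K^2R_t)$.
\item Return the least-squares fit in the span of $\cL'$, computed on rows not used so far.
\end{enumerate}}}
\end{center}

In the \emph{basic version} of \Relay, we take $K=1$ and $r_0=C(b+\tau)$, \List{} is a single call to $D$, and \Contract{} returns its input. The output is the only element of $\cL'$.

\subsection{Main results}

\begin{theorem}\label{thm:sharp}
For every $\eps\in(0,1)$ there is a constant $C_\eps$ with the following property. Let $T\ge1$ be an integer, $\delta\in(0,1/2)$, and $\Lambda=(T/\delta)^{C_\eps}$. In Problem~\ref{prob}, suppose that $D$ is $(W,b,\eps)$-good at $\theta$ and that
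\[
n\ge(1+\eps)W+\Lambda .
\]
Then with probability at least $1-\delta$, \Relay{} returns $\hat\theta$ with
\[
\norm{\hat\theta-\theta}\le C_\eps\Big(2^{-T}R+b+\tau\sqrt{(W+\Lambda)/n}\Big).
\]
It uses at most $\Lambda$ calls to $D$, at most $\Lambda$ products of $X$ or $X^\top$ with a vector, and at most $\Lambda(n+d)$ further operations.
\end{theorem}

For $T=O(\log d)$ and constant $\delta$, the quantity $\Lambda$ is polylogarithmic in $d$. The coefficient of $W$ cannot be made smaller than one. Indeed, projection onto a $W$-dimensional subspace is $(W,0,1/2)$-good at every point of the subspace, and fewer than $W$ measurements do not determine such a point.

Our exponent $C_\eps$ is very large. At the price of a constant factor in $n$, a reliable denoiser needs only as many calls as iterative hard thresholding needs iterations.

\begin{theorem}\label{thm:basic}
Suppose that $D$ is $(W,b,1-\frac{\delta}{4T})$-good at $\theta$ and $n\ge C(W+T^3/\delta^2)$. With probability at least $1-\delta$, the basic version of \Relay{} returns $\hat\theta$ with
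\[
\norm{\hat\theta-\theta}\le C\big(2^{-T}R+b+\tau\sqrt{W/n}\big).
\]
It uses at most $2T$ calls to $D$, $O(T)$ matrix-vector products, and $O((n+d)T^2)$ further operations.
\end{theorem}

\paragraph{Remark.} Both theorems concern Gaussian matrices, with $\theta$ and $e$ fixed before $X$ is drawn. Theorem~\ref{thm:rip} below has neither restriction, but it needs an oracle with a worst-case guarantee.

\subsection{Further results}

Appendix~\ref{app:converse} gives the converse reduction. A regression algorithm with squared error $W\tau^2/n$ for all large $n$ yields a denoiser with squared error $2W\sigma^2$. Thus, for every signal class and polynomially bounded signal-to-noise ratios, the best rate $W$ attainable in polynomial time is the same in the two problems, up to a constant factor and an additive polylogarithm.

Appendix~\ref{app:lagr} shows that a Lagrangian relaxation need not be exact to be useful.

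\begin{corollary}\label{cor:lagr}
Let $\mathcal F$ be a family of supports with code lengths $\ell$ satisfying $\sum_{S\in\mathcal F}e^{-\ell(S)}\le1$, and let $\cost(S)=|S|+\ell(S)$. Suppose an oracle maximizes $c(S)-\lambda\,\cost(S)$ over $\mathcal F$ for given $c\ge0$ and $\lambda>0$. If some $S\in\mathcal F$ has $\cost(S)\le W$ and $\norm{\theta-\theta_S}\le b$, then $O(W+T^3/\delta^2)$ Gaussian measurements and $2T$ oracle calls give error $O(2^{-T}R+b+\tau)$ with probability at least $1-\delta$.
\end{corollary}

For $k$ spikes at mutual distance at least $\Delta$, one can take $W=O\big(k\log(2+\frac{d+\Delta-1}{k}-\Delta)\big)$. The oracle is then the $O(d)$-time dynamic program of \cite{MMS17}, with a multiplier given by a formula.

Appendix~\ref{app:approx} builds a denoiser from any approximation algorithm for the heaviest support. This denoiser also tolerates adversarial noise, which gives a uniform guarantee.

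\begin{theorem}\label{thm:rip}
Let $\M$ be a family of supports of size at most $k$. Suppose an oracle maps every $c\ge0$ to some $\Omega\in\M$ with $c(\Omega)\ge\frac1\alpha\max_{S\in\M}c(S)$. Let $A$ be any matrix with $|\norm{Ax}^2-\norm x^2|\le\norm x^2/(82\alpha)$ for all $x$ supported on a union of two members of $\M$. For every $\theta$ supported on a member of $\M$ and every $e$, given $A\theta+e$ and bounds $R\ge\norm\theta$ and $\nu\ge\norm e$, one can find $\hat\theta$ with
\[
\norm{\hat\theta-\theta}\le2^{-T}R+30\sqrt\alpha\,\nu .
\]
This takes $O(T)$ matrix-vector products and $O(\alpha T\log 2k)$ oracle calls, with $O(d)$ further operations per call.
\end{theorem}

\subsection{Additional related work}

The prediction of \cite{DJM13} concerns approximate message passing (AMP) and is derived from its state evolution. State evolution was proved for separable Lipschitz denoisers by Bayati and Montanari \cite{BM11}. Berthier, Montanari and Nguyen \cite{BMN20} extended it to non-separable, uniformly Lipschitz denoisers, for $n$ proportional to $d$ and a fixed number of iterations. Theirs is the closest result to Theorem~\ref{thm:sharp} that we know. Non-asymptotic analyses for sparse and robust regression appear in \cite{LW24}, and the convex case is treated in \cite{ALMT14,OH16}. We reach the predicted threshold with a different algorithm and make no claim about AMP itself. The usual way to avoid regularity assumptions is to draw fresh measurements in every iteration, which multiplies $n$ by $T$.

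Exact projections for separated sparsity can also be computed as fixed-link shortest paths in Monge graphs, for which Chi and Lian \cite{CL26} recently gave an $O(d\log d)$ bound. For general models, Hegde, Indyk and Schmidt \cite{HIS15} replace the projection by two oracles, a head approximation and a tail approximation. Theorem~\ref{thm:rip} needs only the first. For overlapping groups, greedy selection was analyzed in \cite{JRD16}, with a model size that grows with the target accuracy. Xu and Fan \cite{XF21} use a penalized oracle for gradient-sparse signals.

Several of our tools have precedents. Lemma~\ref{lem:feedback} is in the spirit of the cryptographic principle that two non-adaptively secure systems compose to an adaptively secure one \cite{MPR07}. Excluding a sampler's own answers from its hints is the cavity rule of belief propagation, and pooling all earlier observations is used in long-memory AMP \cite{LHK22}. Our Gaussian approximation uses Stein kernels \cite{NP12}, and its error matches the Wishart-to-Wigner transition \cite{BDER16}. Appendix~\ref{app:approx} draws on smooth boosting \cite{Ser03} and metarounding \cite{CV02}.

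\section{The feedback lemma and the roadmap}

We first explain why samplers can be connected in a loop. Consider $B$ samplers that own disjoint rows and are called $N$ times in total, in a fixed order. Let $\xi$ be randomness independent of all of them. We call the arrangement a \emph{network} if every hint is a function of $\xi$ and of earlier answers of the \emph{other} samplers.

In the \emph{ideal execution} of a network, every answer is replaced by an independent draw from the Gaussian that it imitates. A sampler has \emph{defect} $\varphi$ if the following holds for every fixed sequence of valid hints, of any length up to $L$: the joint density $p$ of its answers and their ideal density $q$ satisfy $\Ex_\lambda(p\|q)\le\varphi(\lambda)$ for all $\lambda\ge1$. In our samplers, each answer has a density conditionally on the sampler's rows, its hints so far, and its earlier answers.

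\begin{lemma}\label{lem:feedback}
Let $\cG$ be an event, determined by $\xi$ and the answers, on which all hints are valid. Suppose that $\cG$ fails with probability at most $\beta$ in the ideal execution.
\begin{enumerate}
\item[(a)] If all samplers have constant defect $\eta$, then $\cG$ fails with probability at most $\beta+B\eta$ in the real execution.
\item[(b)] Suppose all samplers have defect $K_0\lambda^{-1/2}+\eta$, where $K_0\ge1$. There is $C'=C'(B,N,K_0)$ such that, for $\delta\le1/2$ and $\beta,\eta\le\delta^{C'}$, the event $\cG$ fails with probability at most $\delta$ in the real execution.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\xi$ and a transcript of the first $i$ answers. This fixes all hints so far. Given all rows, the density of the transcript is a product of one conditional density per call. Group the factors by sampler and average over the rows. Different samplers own independent rows, so each group averages to the density of that sampler's answers under a \emph{fixed} sequence of hints. Hence the ratio of the real density to the ideal density is
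\[
\prod_{j=1}^B\rho_j^{(i)},
\]
where $\rho_j^{(i)}$ is the fixed-hint ratio $p/q$ of sampler $j$, evaluated at its hints and answers in the transcript. In the ideal execution, conditioning on $\xi$ and on the other samplers' answers fixes the hints of sampler $j$ and leaves its own answers with density $q$. We use this fact in both parts.

(a) Let $\rho_j=\rho_j^{(N)}$. The real probability of $\cG$ is
\[
\E_{\rm ideal}\Big[1_{\cG}\prod_j\rho_j\Big]\ge1-\beta-\sum_j\E_{\rm ideal}\big[(1-\rho_j)_+;\ \text{the hints of $j$ are valid}\big].
\]
By the fact above, each term of the sum is an average of total variation distances that are at most $\eta$.

(b) Let $\lambda_0=1$ and $\lambda_i=(6K_0N\lambda_{i-1}^B/\delta)^2$. Let $F_i$ be the event that, for each $i'\le i$, the hint of call $i'$ is valid and the sampler $j$ answering it has $\rho_j^{(i')}\le\lambda_{i'}$. On $F_i$, all $B$ ratios $\rho^{(i)}_j$ are at most $\lambda_i$.

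Consider the events ``$F_{i-1}$ holds and hint $i$ is invalid'', for $i\le N$, and ``$F_N$ holds and $\cG$ fails''. They are disjoint subsets of the complement of $\cG$. Each is determined by a prefix of the transcript on which the density ratio is at most $\lambda_N^B$. So their total real probability is at most $\lambda_N^B\beta$.

The only other way to fail is that, for some $i$, the event $F_{i-1}$ holds, hint $i$ is valid, and the sampler $j$ answering it has $\rho_j^{(i)}>\lambda_i$. Where $p>\lambda q$ we have $p\le2(p-\lambda q/2)$. So this event has real probability at most
\[
\lambda_{i-1}^B\,\E_{\rm ideal}\big[\rho_j^{(i)};\ \rho_j^{(i)}>\lambda_i,\ \text{the hints of $j$ so far are valid}\big]
\le\lambda_{i-1}^B\big(3K_0\lambda_i^{-1/2}+2\eta\big).
\]
The total failure probability is at most $\delta/2+\lambda_N^B(\beta+2N\eta)$. Since $\lambda_N$ is bounded by a fixed power of $1/\delta$, this is at most $\delta$ when $C'$ is large.
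\end{proof}

\subsection{Roadmap}

It remains to analyze one sampler on fixed hints and to analyze the ideal execution. Part I does the former and proves the next lemma. Part II does the latter.

Fix $\gamma\in(0,1/10]$. Let $\omega=1$ for a twisted sampler and $\omega=0$ for a plain one. With $R_0=\infty$, define
\begin{equation}\label{eq:params}
\kappa_t=R_t^{-2}-R_{t-1}^{-2},\qquad s^2=(1+\omega)(1+7\gamma)^2+\gamma,\qquad \sigma_t^2=\frac{s^2}{m\kappa_t}.
\end{equation}
We have $s^2\le6$ if $\omega=1$, and $s^2\le1+20\gamma\le3$ if $\omega=0$.

\begin{lemma}\label{lem:sampler}
There is a sampler with $m$ \emph{main} rows ($m$ even if $\omega=1$) and $m'$ \emph{guide} rows that imitates $N(\theta,\sigma_t^2I)$ in the following sense. Suppose that the hints contain at most $Q$ vectors in total, that $m'\ge4(Q+1)/\gamma^2$, and that $\norm e\le\gamma R_L\sqrt{\min\{m,m'\}}$. Let
\[
\eta=C\gamma^{-1}\sqrt{L^3/m}+2e^{-\gamma^2m'/8}.
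\]
Then the twisted sampler has defect $\eta$, and the plain sampler has defect $(12/\gamma)^{L^2/4}\lambda^{-1/2}+\eta$.
\end{lemma}

\section{Part I -- Building a sampler}\label{sec:sampler}

In this section $(X,y,e)$ refers to the main rows and $(X',y',e')$ to the guide rows.

For a fixed center $u$, the gradient step $u+X^\top(y-Xu)/m$ is an unbiased observation of $\theta$. Two things prevent a sequence of such steps from being independent and isotropic. First, centers with parallel errors $\theta-u$ produce the same noise, up to scale. Second, the noise has the wrong covariance within the span of the errors. We deal with these in turn.

\subsection{Choosing the centers}

\begin{lemma}\label{lem:balance}
Let $\cA_1\subseteq\dots\subseteq\cA_L$ be affine subspaces of a Euclidean space that do not contain $0$. Let $0=P_0<P_1<\dots<P_L$ satisfy $\mathrm{dist}(0,\cA_t)^2\le1/P_t$. Then one can choose $a_t\in\cA_t$, depending only on $\cA_1,\dots,\cA_t$, so that
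\[
\sum_t(P_t-P_{t-1})\,a_ta_t^\top\preceq I .
\]
\end{lemma}

\begin{proof}
Let $x_t$ be the point of $\cA_t$ nearest to $0$. Put $\mu_t=\norm{x_t}^{-2}\ge P_t$ and $\psi_t=\mu_tx_t$, with $\mu_0=0$ and $\psi_0=0$. For $j\le t$ we have $x_j\in\cA_t$, so $\langle\psi_t,x_j\rangle=1$ and $\langle\psi_t,\psi_j\rangle=\mu_j$. Thus the increments $\psi_t-\psi_{t-1}$ are orthogonal, with squared norms $\mu_t-\mu_{t-1}$. For $\mu\in(\mu_{t-1},\mu_t]$ define
\[
f(\mu)=\frac{\psi_t-\psi_{t-1}}{\mu_t-\mu_{t-1}} .
\]
This is $x_1$ if $t=1$ and an affine combination of $x_t$ and $x_{t-1}$ otherwise, so it lies in $\cA_t$. Moreover, $\int ff^\top$ is an orthogonal projector. Let $a_t$ be the average of $f$ over $(P_{t-1},P_t]\subseteq(0,\mu_t]$. Then $a_t\in\cA_t$, and Jensen's inequality gives $(P_t-P_{t-1})a_ta_t^\top\preceq\int_{P_{t-1}}^{P_t}ff^\top$. Sum over $t$.
\end{proof}

The sampler applies the lemma to residuals on the guide rows. Let
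\[
r(u)=\big((y'-X'u)/\sqrt{m'},\ \gamma R_L\big)\in\R^{m'+1}.
\]
Let $\cA_t$ be the image under $r$ of the span of the first $t$ hints, and let $P_t=((1+3\gamma)R_t)^{-2}$. The last coordinate of $r$ ensures that $0\notin\cA_t$. The $t$-th center $u_t$ is a vector in that span with $r(u_t)=a_t$.

For the analysis, let $H\in\R^{d\times L}$ have columns $\sqrt{\kappa_t}(\theta-u_t)$, and let $E\in\R^{m\times L}$ have columns $\sqrt{\kappa_t}\,e$.

\begin{lemma}\label{lem:centers}
Under the assumptions of Lemma~\ref{lem:sampler}, fix valid hints. With probability at least $1-2e^{-\gamma^2m'/8}$ over $X'$, the distance condition of Lemma~\ref{lem:balance} holds and
\begin{equation}\label{eq:gram}
H^\top H+E^\top E/m\preceq(1+7\gamma)^2I .
\end{equation}
\end{lemma}

\begin{proof}
The singular values of an $m'\times j$ standard Gaussian matrix lie within $\sqrt j+x$ of $\sqrt{m'}$ with probability at least $1-2e^{-x^2/2}$ \cite[Corollary 5.35]{Ver12}. Take $x=\gamma\sqrt{m'}/2$. With the stated probability, $X'/\sqrt{m'}$ preserves lengths up to a factor $1\pm\gamma$ on the span of $\theta$ and the hints.

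A vector $u$ of the $t$-th hint within $R_t$ of $\theta$ then has $\norm{r(u)}\le(1+3\gamma)R_t$, which is the distance condition. By Lemma~\ref{lem:balance}, the matrix with columns $\sqrt{\kappa_t}(y'-X'u_t)/\sqrt{m'}$ has norm at most $1+3\gamma$. Since $\sum_t\kappa_t=R_L^{-2}$, the part of this matrix due to $e'$ has norm at most $\gamma$. Hence $\norm H\le(1+4\gamma)/(1-\gamma)\le1+6\gamma$. In the same way $\norm E\le\gamma\sqrt m$, and \eqref{eq:gram} follows.
\end{proof}

\subsection{The twisted gradient step}

For $\omega=1$, let $J\in\R^{m\times m}$ rotate each consecutive pair of coordinates by a right angle, so that $J^\top=-J$ and $J^2=-I$. Let $\Phi=I+\omega J$, which means $\Phi=I$ for $\omega=0$. Then
\[
\Phi^\top\Phi=(1+\omega)I,\qquad\operatorname{tr}\Phi=m,\qquad\operatorname{tr}\Phi^2=(1-\omega)m .
\]
The purpose of the twist is to make the last trace vanish. Let
\[
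U=\Phi(XH+E)/\sqrt m .
\]
Its $t$-th column is $\sqrt{\kappa_t/m}\,\Phi(y-Xu_t)$, which the sampler can compute. Let $V$ be the upper triangular Cholesky factor with $V^\top V=s^2I-U^\top U$. Let $G\in\R^{d\times L}$ be a fresh standard Gaussian matrix. The $t$-th answer is
\begin{equation}\label{eq:answer}
z_t=u_t+\frac{(X^\top U+GV)_t}{\sqrt{m\kappa_t}},
\end{equation}
where the subscript selects a column. The $t$-th column of $V$ depends only on the first $t$ columns of $U$, so $z_t$ is available in the $t$-th call.

If at some call the distance condition fails, or the leading block of $s^2I-U^\top U$ is not positive definite, the sampler answers with independent $N(0,I)$ vectors from then on. In either case each answer has a conditional density.

We can rewrite \eqref{eq:answer} as $z_t=\theta+Y_t/\sqrt{m\kappa_t}$, where
\[
Y=X^\top U-\sqrt m\,H+GV .
\]
The ideal answers correspond to a matrix $Y$ with independent $N(0,s^2)$ entries.

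\begin{lemma}\label{lem:clt}
Fix $H$ and $E$ satisfying \eqref{eq:gram}. Then $Y$ is within $C\gamma^{-1}\sqrt{L^3/m}$ in total variation of a centered Gaussian matrix with covariance operator
\[
M\longmapsto s^2M+(1-\omega)\,HM^\top H .
\]
The eigenvalues of this operator lie in $[\gamma,2s^2]$, and all but at most $L^2$ of them equal $s^2$.
\end{lemma}

\begin{proof}
\emph{Reducing the dimension.} Rotate $\R^d$ so that $H$ vanishes below its first $d_0=\min\{d,L\}$ rows. Then $U$ depends only on the first $d_0$ columns of $X$. Condition on these columns, and suppose that $s^2I-U^\top U$ is positive definite. The rows of $Y$ below row $d_0$ are independent centered Gaussians with covariance $U^\top U+V^\top V=s^2I$, and they are independent of the top rows. This is the claimed law for those rows. The next step accounts for the case where positive definiteness fails. So we may assume $d=d_0\le L$.

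\emph{Making $V$ deterministic.} By \eqref{eq:gram}, $\E\,U^\top U=(1+\omega)(H^\top H+E^\top E/m)\preceq(s^2-\gamma)I$. Choose $\bar V$ with $\bar V^\top\bar V=s^2I-\E\,U^\top U\succeq\gamma I$, and put $\Xi=U^\top U-\E\,U^\top U$.

The entry $(U^\top U)_{tu}$ is $(1+\omega)/m$ times a sum of $m$ independent terms, and the $i$-th term has variance $O(1+E_{it}^2+E_{iu}^2)$. The columns of $E$ have squared norm $O(m)$. So every entry of $\Xi$ has variance $O(1/m)$, and $\E\norm\Xi_F\le CL/\sqrt m$.

Condition on $X$. If $\norm\Xi_F\le\gamma/2$, then $s^2I-U^\top U$ is positive definite. The relative entropy of $GV$ with respect to $G\bar V$ is then at most $d\norm\Xi_F^2/(2\gamma^2)$, because $x-\log(1+x)\le x^2$ for $|x|\le1/2$. By Pinsker's inequality, replacing $V$ by $\bar V$ costs at most $2\sqrt d\norm\Xi_F/\gamma$ in total variation. If $\norm\Xi_F>\gamma/2$, this bound exceeds one and holds trivially. Its expectation is $O(\gamma^{-1}\sqrt{L^3/m})$.

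\emph{The Stein kernel.} It remains to study $Z+G\bar V$, where $Z=X^\top U-\sqrt m\,H$. Since
\[
\sum_i\frac{\partial U_{it}}{\partial X_{ia}}=\frac{\operatorname{tr}\Phi}{\sqrt m}H_{at}=\sqrt m\,H_{at},
\]
Gaussian integration by parts gives, for smooth $f$ with bounded derivatives,
\begin{equation}\label{eq:stein}
\E[Z_{at}f(Z)]=\E\sum_iU_{it}\frac{\partial f(Z)}{\partial X_{ia}}=\E\sum_{c,u}\Gamma_{at,cu}\,\partial_{cu}f(Z).
\end{equation}
Here $\partial Z_{cu}/\partial X_{ia}=1_{a=c}\,U_{iu}+(X^\top\Phi)_{ci}H_{au}/\sqrt m$, and therefore
\[
\Gamma_{at,cu}=1_{a=c}\,(U^\top U)_{tu}+H_{au}\Psi_{ct},\qquad\Psi=\frac{X^\top\Phi^2(XH+E)}{m}.
\]
We have $\E\Psi=(\operatorname{tr}\Phi^2/m)H=(1-\omega)H$. The entry $m\Psi_{ct}$ is the sum of a Gaussian quadratic form with variance at most $2\norm{\Phi^2}_F^2\norm{H_t}^2=O(m)$ and a linear form with variance $\norm{\Phi^2E_t}^2=O(m)$. Hence
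\begin{equation}\label{eq:disc}
\E\norm{\Gamma-\E\Gamma}_F\le\sqrt d\,\E\norm\Xi_F+\norm H_F\,\E\norm{\Psi-\E\Psi}_F\le C\sqrt{L^3/m}.
\end{equation}

\emph{Interpolation.} By \eqref{eq:stein}, $Z$ is centered with covariance $\E\Gamma$. Let $Z'$ be an independent centered Gaussian with the same covariance. For a measurable set $\mathcal B$, let $f(x)=\Pr[x+G\bar V\in\mathcal B]$. Since $\bar V^\top\bar V\succeq\gamma I$, we can write $f(x)=\E f_0(x+\sqrt\gamma\,g)$ with $0\le f_0\le1$. So for every symmetric $M$,
\[
|\langle\nabla^2f(x),M\rangle|=\gamma^{-1}\big|\E f_0(x+\sqrt\gamma\,g)(g^\top Mg-\operatorname{tr}M)\big|\le\sqrt2\,\gamma^{-1}\norm M_F .
\]
Applying \eqref{eq:stein} to $Z$, and Gaussian integration by parts to $Z'$, gives
\[
\frac{d}{d\lambda}\E f\big(\sqrt\lambda\,Z+\sqrt{1-\lambda}\,Z'\big)=\tfrac12\,\E\big\langle\Gamma-\E\Gamma,\ \nabla^2f\big(\sqrt\lambda\,Z+\sqrt{1-\lambda}\,Z'\big)\big\rangle .
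\]
By \eqref{eq:disc}, $Z+G\bar V$ is within $O(\gamma^{-1}\sqrt{L^3/m})$ of $Z'+G\bar V$ in total variation.

The covariance of $Z'+G\bar V$ has entries $s^21_{a=c}1_{t=u}+(1-\omega)H_{au}H_{ct}$, as claimed. It is at least $\gamma I$ because of the summand $G\bar V$. It is at most $2s^2I$ because $\norm H^2\le s^2$. It differs from $s^2I$ only on the top $d_0\times L$ block.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
We treat $L$ calls; the argument for fewer calls is the same. The ideal density $q$ does not depend on $X'$. By convexity of $\Ex_\lambda$ and Lemma~\ref{lem:centers}, we may therefore condition on an $X'$ for which \eqref{eq:gram} holds, at an additive cost of $2e^{-\gamma^2m'/8}$. Now $H$ is fixed. For $\omega=1$, Lemma~\ref{lem:clt} is exactly the claim.

For $\omega=0$, let $\bar p$ be the Gaussian density from Lemma~\ref{lem:clt}. Let $s^2x_1,\dots,s^2x_j$, with $j\le L^2$, be its eigenvalues other than $s^2$. Each $x_i$ lies in $[\gamma/3,2]$, so
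\[
\E_{\bar p}\,(\bar p/q)^{1/2}=\prod_ix_i^{-1/4}\,\E e^{(x_i-1)g_i^2/4}\le\big((3/\gamma)^{1/4}\sqrt2\big)^{L^2}=(12/\gamma)^{L^2/4}.
\]
Markov's inequality gives $\Ex_\lambda(\bar p\|q)\le\Pr_{\bar p}[\bar p/q>\lambda]\le(12/\gamma)^{L^2/4}\lambda^{-1/2}$. Adding the total variation distance to $\bar p$ completes the proof.
\end{proof}

\section{Part II -- Closing the loop}\label{sec:loop}

When the radii halve, $\kappa_t\ge\frac34R_t^{-2}$. So by \eqref{eq:params}, a twisted sampler whose current radius is $r$ imitates a Gaussian of variance at most $8r^2/m$. We will also use that the choice of $L$ in \Relay{} gives
\begin{equation}\label{eq:RL}
r_0\le R_L\le2^{1-T}R+2r_0 .
\end{equation}

\subsection{The basic version}

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
Take $\gamma=1/10$ and $m=m'=2\lfloor n/8\rfloor$ for both samplers. Each receives at most $T$ vectors. When the constants in $n$ and $r_0$ are large, Lemma~\ref{lem:sampler} applies with $\eta\le\delta/4$. The samplers form a network, where $\xi$ consists of the coins of $D$.

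Let $\cG$ be the event that, in every round $t$, both calls to $D$ have squared error at most $8WR_t^2/m+b^2$. This quantity is at most $R_t^2/4$, so all hints are valid on $\cG$. In the ideal execution, $\cG$ fails with probability at most $\delta/2$. By Lemma~\ref{lem:feedback}(a), it fails with probability at most $\delta$ in the real execution. On $\cG$, the output has error at most $\sqrt{8W/m}\,R_L+b$, and \eqref{eq:RL} gives the stated bound.

A call to a sampler needs $O(1)$ matrix-vector products. Updating an orthonormal basis for the directions of $\cA_t$, forming $u_t$, and extending $V$ and $GV$ take $O((n+d)T+T^2)$ operations. Since $T\le n$, the operation count follows.
\end{proof}

\subsection{Unreliable denoisers}

From now on we assume the hypotheses of Theorem~\ref{thm:sharp}. Set
\[
B=\lceil100/\eps\rceil,\qquad\gamma=1/B,\qquad K=5/\sqrt\gamma .
\]
For a vector $z$ that imitates $N(\theta,\sigma^2I)$, the routine $\List(z)$ returns the $M$ vectors
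\[
D\Big(z+\sigma\sqrt{(1+\gamma)^2-1}\;g_i,\ (1+\gamma)\sigma\Big),\qquad i=1,\dots,M,
\]
where the $g_i$ are independent. We choose $M$ later.

\begin{lemma}\label{lem:list}
If $z\sim N(\theta,\sigma^2I)$, then with probability at least $1-\eps^{-2}M^{-\gamma}$, some vector of $\List(z)$ has squared error at most $(1+\gamma)^2W\sigma^2+b^2$.
\end{lemma}

\begin{proof}
Let $h(x)$ be the probability that $D$ meets this bound on the input $\theta+(1+\gamma)\sigma x$. Then $0\le h\le1$ and $\E h(g)\ge\eps$. Write $z=\theta+\sigma x$ and $\rho=1/(1+\gamma)$. Given $x$, the calls succeed independently, each with probability $\pi(x)=\E h(\rho x+\sqrt{1-\rho^2}\,g)$.

Borell's reverse hypercontractive inequality \cite{Bor82} states that $\norm\pi_q\ge\norm h_p$ under the Gaussian measure whenever $q<p<1$ and $\rho^2\le(1-p)/(1-q)$. Take $p=1-\rho$ and $q=-\gamma$. Since $\norm h_p\ge\eps^{1/p}$, we obtain $\E\pi^{-\gamma}\le\eps^{-\gamma/p}=\eps^{-1-\gamma}$. The failure probability is $\E(1-\pi)^M\le\E(M\pi)^{-\gamma}\le\eps^{-2}M^{-\gamma}$.
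\end{proof}

\subsection{A constant contraction at the sharp threshold}

The basic version loses a constant factor, in particular through the twist and because each call to $D$ sees only one sampler. \Contract{} avoids these losses, but our analysis of it covers only a constant number of rounds.

It has $B$ plain samplers, each with $m=\lfloor(1-6\gamma)\gamma n\rfloor$ main rows and $m'=\lfloor\gamma^2n\rfloor$ guide rows. They are restarted, on the same rows, whenever \Contract{} is called. On input $(\cL,r)$, their radii are $r_t=(1-\gamma)^{t-1}r$ for $1\le t\le L_0$, where $L_0$ is the least integer with $(1-\gamma)^{L_0}\le1/(2K^2)$.

Every sampler is called once per round. In round $1$ its hint is $\cL$. For each $j$ and $t$, let $\bar z_{j,t}$ be the average of all answers given in rounds $1,\dots,t$ by samplers other than $j$, weighted by their inverse ideal variances. The hint of sampler $j$ in round $t+1$ is $\List(\bar z_{j,t})$. The output is $\List(\bar z_{1,L_0})$.

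\begin{lemma}\label{lem:contract}
There is a constant $C_\eps$ with the following property. Let $\delta_1\le1/2$, $M\ge\delta_1^{-C_\eps}$, $n\ge\max\{(1+\eps)W,\ C_\eps M\}$, and $r\ge C_\eps(b+\tau)$. Fix a list $\cL$ of at most $M$ vectors, one of which is within $r$ of $\theta$. With probability at least $1-\delta_1$, the list $\Contract(\cL,r)$ has a vector within $r/(2K^2)$ of $\theta$.
\end{lemma}

\begin{proof}
The samplers form a network. The $\kappa_t$ telescope, so in the ideal execution $\bar z_{j,t}\sim N(\theta,\sigma^2I)$ with
\[
\sigma^2=\frac{s^2r_t^2}{(B-1)m}\le\frac{(1+20\gamma)\,r_t^2}{(1-8\gamma)\,n}.
\]
The assumption on $r$ gives $b^2\le\gamma r_t^2$, and also the noise condition of Lemma~\ref{lem:sampler}. Recall that $W/n\le1/(1+100\gamma)$ and $\gamma\le1/100$. By Lemma~\ref{lem:list}, except with probability $\eps^{-2}M^{-\gamma}$, some vector of $\List(\bar z_{j,t})$ has squared error at most
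\[
\Big(\frac{(1+\gamma)^2(1+20\gamma)}{(1-8\gamma)(1+100\gamma)}+\gamma\Big)r_t^2\le\Big(\frac{1+34\gamma}{1+100\gamma}+\gamma\Big)r_t^2\le(1-\gamma)^2r_t^2 .
\]
Let $\cG$ be the event that this holds for all $j\le B$ and $t\le L_0$. On $\cG$ all hints are valid and the output is as claimed. Its ideal failure probability is at most $\beta=BL_0\eps^{-2}M^{-\gamma}$.

Apply Lemma~\ref{lem:feedback}(b) with $N=BL_0$ and $K_0=(12/\gamma)^{L_0^2/4}$. These depend only on $\eps$, and Lemma~\ref{lem:sampler} gives $\eta=O_\eps(n^{-1/2})$. So $\beta,\eta\le\delta_1^{C'}$ once $C_\eps$ is large.
\end{proof}

\subsection{Wrapping up -- reusing the same rows}

Lemma~\ref{lem:contract} needs an input that is independent of the rows of \Contract. The two twisted samplers restore this independence in every round. They own few rows and may enlarge the error by a factor $K^2$, which \Contract{} then wins back.

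\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $m_1=2\lfloor\gamma n/2\rfloor\ge\gamma n/2$. Give each of $\mathsf A$ and $\mathsf A'$ exactly $m_1$ main rows and $m_1$ guide rows, and keep $m_1$ rows for the final fit. \Contract{} owns at most $(1-5\gamma)n$ rows, so there are enough. Let $\delta_1=\delta/(8T)$. Choose $M=(T/\delta)^{O_\eps(1)}$ large enough for Lemma~\ref{lem:contract} and so that $\eps^{-2}M^{-\gamma}\le\delta_1$. Then choose the exponent in $\Lambda$ so large that $n\ge\Lambda$ meets the requirements of Lemmas~\ref{lem:sampler} and~\ref{lem:contract}, that the twisted samplers have defect at most $\delta/8$, and that $\gamma\Lambda\ge16M/\delta$.

\emph{The loop.} Let $\xi$ consist of the rows of \Contract{} and all coins of \Contract{} and \List. Each hint of $\mathsf A'$ is a function of $\xi$ and the latest answer of $\mathsf A$. Each hint of $\mathsf A$ after the first is a function of $\xi$ and the latest answer of $\mathsf A'$. So $\mathsf A$ and $\mathsf A'$ form a network.

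Consider its ideal execution. By Lemma~\ref{lem:list}, except with probability $\delta_1$, an answer at radius $r$ produces a list containing a vector with squared error at most
\begin{equation}\label{eq:outer}
10Wr^2/m_1+b^2\le K^2r^2 .
\end{equation}
So in round $t$, except with probability $2\delta_1$, the hint of $\mathsf A'$ is valid and the input of \Contract{} has a vector within $K^2R_t$ of $\theta$. That input is computed from one ideal answer and fresh coins, so it is independent of the rows of \Contract. By Lemma~\ref{lem:contract}, the next hint of $\mathsf A$ is then valid, except with probability $\delta_1$. Different rounds are dependent, but we only take a union bound over them.

By Lemma~\ref{lem:feedback}(a), all these events hold in the real execution, except with probability $3T\delta_1+\delta/4<3\delta/4$. In that case, by \eqref{eq:RL} and the left side of \eqref{eq:outer}, the distance from $\theta$ to the span of the last list $\cL'$ is
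\begin{equation}\label{eq:dist}
O_\eps\big(2^{-T}R+b+\tau\sqrt{W/n}\big).
\end{equation}

\emph{The final fit.} Fix this span, of dimension $j\le M$, and decompose $\theta=\theta_\parallel+\theta_\perp$ accordingly. Let $(X_1,e_1)$ belong to the unused rows. In an orthonormal basis of the span, $X_1$ restricts to an $m_1\times j$ standard Gaussian matrix $F$. We have $\hat\theta-\theta_\parallel=F^+w$, where $F^+$ is the pseudoinverse and $w=X_1\theta_\perp+e_1$ is independent of $F$. Rotation invariance and the inverse Wishart formula $\E\operatorname{tr}(F^\top F)^{-1}=j/(m_1-j-1)$ give
\[
\E\norm{\hat\theta-\theta_\parallel}^2=\frac{j}{m_1-j-1}\cdot\frac{\E\norm w^2}{m_1}\le\frac{2M}{m_1}\Big(\norm{\theta_\perp}^2+\frac{\tau^2n}{m_1}\Big).
\]
By Markov's inequality, $\norm{\hat\theta-\theta_\parallel}^2\le\norm{\theta_\perp}^2+O_\eps(\tau^2\Lambda/n)$ except with probability $\delta/4$. Together with \eqref{eq:dist}, this proves the error bound.

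\emph{Cost.} The algorithm calls $D$ a total of $O_\eps(TM)$ times and handles $O_\eps(TM)$ vectors in $\R^d$ or $\R^n$. It multiplies each by a submatrix of $X$ or $X^\top$ at most $O_\eps(1)$ times. The rest is linear algebra on these vectors, which takes $(n+d)(T/\delta)^{O_\eps(1)}$ operations.
\end{proof}

\section{Conclusions}

For Gaussian measurements, an efficient denoiser is all that efficient recovery requires, and its risk gives a sufficient number of measurements up to a factor $1+\eps$. Our samplers rely on rotation invariance. It would be interesting to build them for matrices with fast multiplication, and to bring the exponent in Theorem~\ref{thm:sharp} down to a practical size. We have not tested the algorithms experimentally.

\appendix

\section{From regression to denoising}\label{app:converse}

This direction is an elementary instance of the equivalence between regression and white noise \cite{BL96}.

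\begin{proposition}
Let $\norm\theta\le R$, $n\ge\max\{16,\,4(R/\sigma)^4\}$, and $\tau^2=2n\sigma^2$. From $z\sim N(\theta,\sigma^2I)$ one can generate, in $O(nd)$ operations, a pair within total variation distance $1/4$ of $(X,X\theta+\tau g)$. Hence a regression algorithm with squared error at most $W\tau^2/n$ with probability $3/4$ gives a denoiser with squared error at most $2W\sigma^2$ with probability $1/2$.
\end{proposition}

\begin{proof}
Draw $y\sim N(0,\tau^2I_n)$ and let $c=\sigma\norm y/\tau^2$. By Chebyshev's inequality, $c\le1$ except with probability $2/n\le1/8$. In that case let $u=y/\norm y$, let $G$ be a standard Gaussian matrix, and set
\[
X=u\big(cz/\sigma+\sqrt{1-c^2}\,g\big)^\top+(I-uu^\top)G .
\]
Given $y$, this is $y\theta^\top/\tau^2$ plus a standard Gaussian matrix.

Compare the latter law with the true one row by row. Put $a=\norm\theta/\tau$. The laws differ only in the pair formed by the component of the row along $\theta$ and by $y_i/\tau$. This pair is a centered Gaussian with covariance $\left(\begin{smallmatrix}1+a^2&a\\a&1\end{smallmatrix}\right)$ in the simulation and $\left(\begin{smallmatrix}1&a\\a&1+a^2\end{smallmatrix}\right)$ in the true law. The relative entropy is $a^4/2$ per row. Pinsker's inequality bounds the distance by $\sqrt n\,a^2/2\le R^2/(4\sigma^2\sqrt n)\le1/8$.
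\end{proof}

\section{Lagrangian relaxations}\label{app:lagr}

\begin{proof}[Proof of Corollary~\ref{cor:lagr}]
We use penalized least squares, as in \cite{BBM99}. Let $D(z,\sigma)=z_{\hat S}$, where $\hat S$ is the oracle's answer for $c_i=z_i^2$ and $\lambda=9\sigma^2$. Scale so that $\sigma=1$. Since $\E e^{\norm{g_\Omega}^2/4}\le e^{|\Omega|}$, with probability at least $1-e^{-x}$ we have $\norm{g_\Omega}^2\le4(\cost(\Omega)+x)$ for all $\Omega\in\mathcal F$. On this event, optimality of $\hat S$ gives
\[
\norm{z_{S\setminus\hat S}}^2+9\,\cost(\hat S)\le\norm{z_{\hat S\setminus S}}^2+9W\le2b^2+8\,\cost(\hat S)+8x+9W .
\]
Therefore
\[
\norm{z_{\hat S}-\theta}^2\le\norm{g_{\hat S}}^2+b^2+2\norm{z_{S\setminus\hat S}}^2+2\norm{g_S}^2\le9b^2+44(W+x).
\]
Take $x=\log(4T/\delta)$ and apply Theorem~\ref{thm:basic}.
\end{proof}

For separated sparsity, let $\mathcal F$ contain all $\Delta$-separated subsets of $[d]$. Such a set $S$ describes a tiling of $[d+\Delta-1]$ by $|S|$ tiles of length $\Delta$ and by blank tiles of length one. Draw tiles independently, choosing the first kind with probability $q$. This shows that
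\[
e^{-\ell(S)}=q^{|S|}(1-q)^{d+\Delta-1-\Delta|S|}
\]
sums to at most one. The resulting cost is affine in $|S|$, so the oracle is the routine \textsc{ProjLagr} of \cite{MMS17}. With $f=d+\Delta-1-k\Delta$ and $q=k/(2k+f)$, every separated $k$-set has cost at most $k\log(2+f/k)+2k$.

\section{Approximate maximization}\label{app:approx}

\begin{lemma}\label{lem:boost}
In the setting of Theorem~\ref{thm:rip}, let $z=\theta+\zeta$, where $\theta$ is supported on $S\in\M$. Suppose we know $N>0$ with $\norm{\zeta_\Omega}^2\le N$ for all $\Omega\in\M$. With $O(\alpha\log2k)$ oracle calls one can find a set $\hat S$ with $\norm{z_{\hat S}-\theta}^2\le50\alpha N$. Moreover, $1_{\hat S}\le\sum_{\Omega\in\M}\mu_\Omega1_\Omega$ for some $\mu\ge0$ with $\sum_\Omega\mu_\Omega\le32\alpha$.
\end{lemma}

\begin{proof}
Let $w_i=\min\{z_i^2,9\alpha N\}$, and start with $c_i=\min\{w_i,\alpha N/k\}$. Run $P=4\lceil\log_29k\rceil$ phases. In a phase, as long as the oracle's answer $\Omega$ has $c(\Omega)>2N$, halve $c$ on $\Omega$. Then end the phase by replacing every $c_i$ with $\min\{2c_i,w_i\}$. Let $\hat S$ consist of the coordinates that were halved at least $P/4$ times.

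When the halving stops, $c(S)\le2\alpha N$. So $c(S)\le4\alpha N$ at the start of every phase. Since $c(\Omega\setminus S)\le\norm{\zeta_\Omega}^2\le N$, each halving lowers $c(S)$ by more than $N/2$. Hence there are at most $8\alpha P$ halvings in total. Giving weight $4/P$ to the set used in each halving defines $\mu$. It follows that $\norm{\zeta_{\hat S}}^2\le32\alpha N$.

Now let $i\notin\hat S$ with $w_i>0$. The weight $c_i$ starts at $w_i/(9k)$ or more, never exceeds $w_i$, and is halved fewer than $P/4$ times. So it can be fully doubled at most $P/2$ times. In at least $P/2$ phases, therefore, $c_i\ge w_i/2$ when the halving stops. Summing $c(S)\le2\alpha N$ over the phases gives $w(S\setminus\hat S)\le8\alpha N$. This is below the cap $9\alpha N$, so $\norm{z_{S\setminus\hat S}}^2\le8\alpha N$. Finally,
\[
\norm{z_{\hat S}-\theta}^2\le\norm{\zeta_{\hat S}}^2+2\norm{z_{S\setminus\hat S}}^2+2\norm{\zeta_S}^2\le50\alpha N .\qedhere
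\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rip}]
Maintain an estimate $\hat\theta$ and a bound $r\ge\norm{\hat\theta-\theta}$, starting from $\hat\theta=0$ and $r=R$. In each iteration apply Lemma~\ref{lem:boost} to $z=\hat\theta+A^\top(A\theta+e-A\hat\theta)$, and replace $\hat\theta$ by $z_{\hat S}$. With $h=\hat\theta-\theta$, the noise in $z$ is $\zeta=(I-A^\top A)h+A^\top e$.

The vector $h$ is supported on $S$ and on the set found in the previous iteration. So there is a random $\Omega'\in\M$ with $p_i=\Pr[i\in\Omega']\ge1/(33\alpha)$ on the support of $h$. Define $h'_i=h_i1_{i\in\Omega'}/p_i$ on that support and $h'_i=0$ elsewhere. Then $\E h'=h$ and $\E\norm{h'}^2\le33\alpha r^2$.

For $\Omega\in\M$, the assumption on $A$ gives $\norm{((I-A^\top A)h')_\Omega}\le\norm{h'}/(82\alpha)$ and $\norm{(A^\top e)_\Omega}\le2\nu$. By Jensen's inequality, the lemma applies with $\sqrt N=\sqrt{33\alpha}\,r/(82\alpha)+2\nu$. The new error is at most $\sqrt{50\alpha N}\le r/2+15\sqrt\alpha\,\nu$, which becomes the new $r$. Iterating $T$ times proves the theorem.
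\end{proof}

\begin{thebibliography}{99}\small\itemsep0pt
\bibitem{ALMT14} D. Amelunxen, M. Lotz, M. McCoy, J. Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3, 2014.
\bibitem{BCDH10} R. Baraniuk, V. Cevher, M. Duarte, C. Hegde. Model-based compressive sensing. \emph{IEEE Trans. Inf. Theory} 56, 2010.
\bibitem{BBM99} A. Barron, L. Birg\'e, P. Massart. Risk bounds for model selection via penalization. \emph{Probab. Theory Related Fields} 113, 1999.
\bibitem{BM11} M. Bayati, A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inf. Theory} 57, 2011.
\bibitem{BMN20} R. Berthier, A. Montanari, P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. \emph{Inf. Inference} 9, 2020.
\bibitem{Bor82} C. Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.} 180, 1982.
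\bibitem{BL96} L. Brown, M. Low. Asymptotic equivalence of nonparametric regression and white noise. \emph{Ann. Statist.} 24, 1996.
\bibitem{BDER16} S. Bubeck, J. Ding, R. Eldan, M. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms} 49, 2016.
\bibitem{CV02} R. Carr, S. Vempala. Randomized metarounding. \emph{Random Structures Algorithms} 20, 2002.
\bibitem{CL26} S. Chi, J. Lian. A deterministic $O(n\log n)$ algorithm for fixed-link shortest paths in concave Monge graphs. arXiv:2611.37194, 2026.
\bibitem{DJM13} D. Donoho, I. Johnstone, A. Montanari. Accurate prediction of phase transitions in compressed sensing via a connection to minimax denoising. \emph{IEEE Trans. Inf. Theory} 59, 2013.
\bibitem{HIS15} C. Hegde, P. Indyk, L. Schmidt. Approximation algorithms for model-based compressive sensing. \emph{IEEE Trans. Inf. Theory} 61, 2015.
\bibitem{JRD16} P. Jain, N. Rao, I. Dhillon. Structured sparse regression via greedy hard-thresholding. NIPS 2016.
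\bibitem{LW24} G. Li, Y. Wei. A non-asymptotic distributional theory of approximate message passing for sparse and robust regression. Preprint, 2024.
\bibitem{LHK22} L. Liu, S. Huang, B. Kurkoski. Sufficient statistic memory approximate message passing. ISIT 2022.
\bibitem{MMS17} A. M\k{a}dry, S. Mitrovi\'c, L. Schmidt. A fast algorithm for separated sparsity via perturbed Lagrangians. arXiv:1712.08130, 2017.
\bibitem{MPR07} U. Maurer, K. Pietrzak, R. Renner. Indistinguishability amplification. CRYPTO 2007.
\bibitem{MMB16} C. Metzler, A. Maleki, R. Baraniuk. From denoising to compressed sensing. \emph{IEEE Trans. Inf. Theory} 62, 2016.
\bibitem{NP12} I. Nourdin, G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.
\bibitem{OH16} S. Oymak, B. Hassibi. Sharp MSE bounds for proximal denoising. \emph{Found. Comput. Math.} 16, 2016.
\bibitem{Ser03} R. Servedio. Smooth boosting and learning with malicious noise. \emph{J. Mach. Learn. Res.} 4, 2003.
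\bibitem{Ver12} R. Vershynin. Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing: Theory and Applications}. Cambridge University Press, 2012.
\bibitem{XF21} S. Xu, Z. Fan. Iterative alpha expansion for estimating gradient-sparse signals from linear measurements. \emph{J. R. Stat. Soc. Ser. B} 83, 2021.
\end{thebibliography}

\end{document}
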